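\documentclass[11pt,fleqn]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The sharp threshold in Bareket's conjecture and the optimality of spherical shells in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent\textsc{Abstract.} We maximize the first Robin eigenvalue $\lambda_1(\beta,\Omega)$, with $\beta<0$, among all bounded Lipschitz domains of $\R^N$ having the volume of the unit ball. For every sufficiently large $N$ and every $\beta\in[-\sqrt N,0[$, we prove that the maximizers are balls or spherical shells. As a consequence, we find in these dimensions the exact range of validity of Bareket's conjecture: the ball is a maximizer if and only if $|\beta|\le b_N$, where $b_N$ is the first crossing between the ball and a shell, and
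\[
b_N=\log N+\tfrac12\log(2e\log N)+o(1).
\]
The proof rests on an isoperimetric inequality for cavities of arbitrary shape, valid in every dimension and for every $\beta<0$.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Omega$ be a bounded Lipschitz domain of $\R^N$, $N\ge2$, and let $\beta\in\R$. We study the first Robin eigenvalue
\begin{equation}\label{eig}
\lambda_1(\beta,\Omega)=\min_{\psi\in H^1(\Omega)\setminus\{0\}}
\frac{\displaystyle\int_\Omega|\nabla\psi|^2dx+\beta\int_{\de\Omega}\psi^2d\cH^{N-1}}{\displaystyle\int_\Omega\psi^2dx}.
\end{equation}
The minimizers solve $-\Delta u=\lambda_1(\beta,\Omega)u$ in $\Omega$, with $\de_\nu u+\beta u=0$ on $\de\Omega$.

For $\beta>0$, the ball minimizes \eqref{eig} at fixed volume, by the Bossel--Daners inequality. For $\beta<0$, Bareket \cite{B} conjectured that the ball is a maximizer. This is true among domains close to a ball \cite{FNT}. However, Freitas and Krej\v ci\v r\'ik \cite{FK} showed that a spherical shell does better when $|\beta|$ is large, while in the plane the disk is optimal when $|\beta|$ is small. Further results for small $|\beta|$ concern starshaped domains \cite{KP}, the Finsler setting \cite{PT} and convex domains \cite{GKP}. Della Pietra and Piscitelli \cite{DP} bounded $\lambda_1$ sharply by a one dimensional eigenvalue on mean convex domains, and pointed out that the optimal value of $\beta$ in Bareket's conjecture was not known.

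The picture conjectured in \cite{FK,AFK} is that the maximizer is a ball up to a critical value of $|\beta|$, and a spherical shell beyond it. Recently Dai, Sun and Zhang \cite{DSZ} determined the critical value for $N=2$, by a computer-assisted proof. At fixed perimeter there is no transition: the ball is always optimal, by \cite{AFK} in the plane, \cite{BFNT} for convex sets and Zhao \cite{Z} in general. At fixed volume, to our knowledge, the critical value has not been determined in any dimension $N\ge3$.

We determine it in all sufficiently large dimensions, and we prove the conjectured symmetry well beyond it. Since $\lambda_1(\beta,s\Omega)=s^{-2}\lambda_1(s\beta,\Omega)$, we may fix the volume of the unit ball $B_1$. The radial competitors are
\[
A_0=B_1,\qquad A_a=\{a<|x|<(1+a^N)^{1/N}\},\quad a>0.
\]

\begin{thm}\label{main1}
There is an absolute constant $N_0$ with the following property. Let $N\ge N_0$ and $-\sqrt N\le\beta<0$. Then every bounded Lipschitz domain $\Omega\subset\R^N$ with $|\Omega|=|B_1|$ satisfies
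\[
\lambda_1(\beta,\Omega)\le\max_{a\ge0}\lambda_1(\beta,A_a).
\]
Equality holds if and only if $\Omega$ is a translate of a set $A_a$ attaining the maximum.
\end{thm}

No convexity, curvature or topological assumption is made on $\Omega$. The transition takes place inside the range of Theorem \ref{main1}, and it occurs only once.

\begin{thm}\label{main2}
For $N\ge N_0$ there are $b_N>0$ and $a_N>0$ such that, among bounded Lipschitz domains of volume $|B_1|$:
\begin{enumerate}
\item if $-b_N<\beta<0$, the ball is the only maximizer of $\lambda_1(\beta,\cdot)$, up to translations;
\item if $\beta=-b_N$, both $B_1$ and $A_{a_N}$ are maximizers;
\item if $\beta<-b_N$, then $\lambda_1(\beta,A_{a_N})>\lambda_1(\beta,B_1)$.
\end{enumerate}
Moreover, as $N\to\infty$,
\[
b_N=\log N+\tfrac12\log(2e\log N)+o(1),\qquad a_N=\frac{1+o(1)}{\sqrt{2\log N}}.
\]
\end{thm}

In particular, for $-\sqrt N\le\beta<-b_N$ all maximizers are genuine shells. The constant $N_0$ given by the proof is very large. Our method does not identify the maximizers for $3\le N<N_0$ or for $\beta<-\sqrt N$.

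The main difficulty lies in the cavities of $\Omega$, which may be numerous, irregular, or joined to the exterior by channels. We treat them through an isoperimetric inequality (Proposition \ref{cavity}) that requires no restriction on $N$ or $\beta$. It also gives the following result.

\begin{thm}\label{main3}
Let $N\ge2$ and $\beta<0$. Let $\Omega\subset B_R$ be a Lipschitz domain such that $D=B_R\setminus\overline\Omega$ is compactly contained in $B_R$, and let $|D|=|B_a|>0$. Then
\[
\lambda_1(\beta,\Omega)\le\lambda_1(\beta,B_R\setminus\overline{B_a}),
\]
with equality if and only if $\Omega=B_R\setminus\overline{B_a}$.
\end{thm}

To prove the cavity inequality, we touch from below the logarithm of the solution of an obstacle problem with cones of increasing slope. The distribution function of the distance between the vertex and the contact point turns out to be a subsolution of a linear equation, which all shells solve exactly. An obstacle $u\ge1$ and the levels of $|\nabla\log u|$ were used in the plane in \cite{DSZ}. Our use of contact sets comes from Cabr\'e's proof of the isoperimetric inequality \cite{C}, and one step is the Jacobian estimate of Heintze and Karcher \cite{HK}. For the outer boundary we follow the second order analysis of Fuglede \cite{Fu}, measuring the oscillation of the normal as in \cite{FJ}.

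Section 2 collects the tools we need, and Section 3 deals with the radial problem. Section 4 contains three comparison results, from which the theorems are deduced in Section 5.

\section{Notation and preliminaries}
We write $b=-\beta>0$, $\omega=|B_1|$, $r=|x|$ and $\theta=x/r$. The perimeter is denoted by $P$, the reduced boundary by $\de^*$ and the outer normal by $\nu$. We put $\nu_r=\nu\cdot\theta$ and $\nu_\tau=\nu-\nu_r\theta$. The measure is omitted from integrals when it is clear. The letters $c,C$ denote positive absolute constants, and $o(1)$ is a quantity which tends to zero as $N\to\infty$, uniformly in everything else.

\subsection{The first eigenvalue}
The eigenvalue $\lambda_1(\beta,\Omega)$ is simple and has a positive eigenfunction $u$. It is differentiable in $b$, with derivative $-\int_{\de\Omega}u^2/\int_\Omega u^2$. The test functions $1$ and $e^{bx_1}$ give
\begin{equation}\label{easy}
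\lambda_1(\beta,\Omega)\le-b\,P(\Omega)/|\Omega|,\qquad \lambda_1(\beta,\Omega)<-b^2 .
\end{equation}
For $k>b$ we set
\[
Q_G(\varphi)=\int_G(|\nabla\varphi|^2+k^2\varphi^2)-b\int_{\de^*G}\varphi^2,\qquad
\cE(\varphi)=|\nabla\varphi|^2+k^2(\varphi^2-1).
\]
Thus $\lambda_1(\beta,\Omega)\ge-k^2$ means $Q_\Omega\ge0$, and
\begin{equation}\label{basic}
k^2|\Omega|=Q_\Omega(\varphi)+b\int_{\de\Omega}\varphi^2-\int_\Omega\cE(\varphi).
\end{equation}
If $\varphi_1,\varphi_2\ge1$ are Lipschitz, then $0\le\cE(\max\{\varphi_1,\varphi_2\})\le\cE(\varphi_1)+\cE(\varphi_2)$ a.e.

\subsection{Isoperimetric inequalities and slicing}
The quantitative isoperimetric inequality \cite[Theorem 1.1]{FMP} has a constant of polynomial growth: if $|\Omega|=\omega$, then
\begin{equation}\label{fmp}
\min_{x_0}|\Omega\triangle B_1(x_0)|\le CN^9\,\omega\Big(\frac{P(\Omega)}{N\omega}-1\Big)^{1/2}.
\end{equation}
We need two facts about $\Sp$, $N\ge3$, which follow from its Ricci curvature being $N-2$ (see \cite[Sections 4.7 and 8.5]{BGL}). A set $E\subset\Sp$ of relative measure $p\le1/2$ satisfies
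\begin{equation}\label{levy}
P_{\Sp}(E)\ge c\sqrt{N\log(1/p)}\;\cH^{N-1}(E),
\end{equation}
and the heat semigroup satisfies
\begin{equation}\label{heat}
\|\nabla e^{t\Delta}\delta\|_\infty\le(2t)^{-1/2}\|\delta\|_\infty .
\end{equation}

We also use the standard slicing of a Lipschitz domain (see \cite{M}). Almost every ray from the origin meets $\de\Omega\setminus\{0\}$ in a locally finite set, entering $\Omega$ where $\nu_r<0$ and leaving it where $\nu_r>0$. The Jacobian of $x\mapsto\theta$ on $\de\Omega$ is $|\nu_r|r^{1-N}$, and the coarea factor of $x\mapsto r$ is $|\nu_\tau|$.

\subsection{A regularized problem}
The following device avoids any question of boundary regularity. Let $G$ be a bounded Lipschitz domain, or the complement of a bounded set of finite perimeter. Let $\eta_\eps$ be the Gaussian probability density proportional to $e^{-|x|^2/2\eps^2}$, and put
\[
\chi=1_G*\eta_\eps,\qquad\pi=(\cH^{N-1}|_{\de^*G})*\eta_\eps .
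\]
Then $|\nabla\chi|\le\pi$ and $\int\pi=P(G)$. For $0<b'<b$ let
\[
\mathcal Lu=-\dive(\chi\nabla u)+(k^2\chi-b'\pi)u,
\]
and let $Q^\eps$ be the quadratic form of $\mathcal L$.

\begin{lem}\label{moll}
\begin{enumerate}
\item If $\delta=\dist(x,G)>0$, then $\pi(x)/\chi(x)\ge\delta/\eps^2-(N-1)/\delta$.
\item If $Q_G\ge0$ on Lipschitz functions with compact support, then for such functions $Q^\eps(\varphi)\ge(1-b'/b)\int\chi(|\nabla\varphi|^2+k^2\varphi^2)$.
\item Let $u\in W^{2,q}_{loc}(\R^N)$, $q>N$, with $u>0$ and $\mathcal Lu\ge0$. If $\psi\in C^2$ touches $\log u$ from below at $x$, then at $x$
\begin{equation}\label{touch}
\Delta\psi+|\nabla\psi|^2+(b'-|\nabla\psi|)\,\pi/\chi\le k^2 .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply the divergence theorem in $G$ to the field $y\mapsto\eta_\eps(y-x)\frac{y-x}{|y-x|}$. For (2), average $Q_G(\varphi(\cdot+y))\ge0$ against $\eta_\eps(y)$. For (3), note that $w=\log u$ satisfies
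\begin{equation}\label{logeq}
\dive(\chi\nabla w)+\chi|\nabla w|^2+b'\pi\le k^2\chi\quad\text{a.e.},
\end{equation}
and use $|\nabla\chi|\le\pi$ and Bony's maximum principle \cite{Bo}.
\end{proof}

\section{A one dimensional problem}
If $u$ is a positive radial solution of $\Delta u=k^2u$, then $F=u'/u$ solves
\begin{equation}\label{ric}
F'=k^2-F^2-\frac{N-1}rF .
\end{equation}
We denote by $f$ the solution with $f(0)=0$.

\begin{lem}\label{lemf}
The function $z=rf'/f$ satisfies
\[
\frac{N-1}{N-1+2rf}\le z\le\frac{N+3}{N+3+2rf}.
\]
In particular $f$ is increasing and concave, $f'\le f/r$, and
\begin{equation}\label{fbounds}
f^2+(N-1)f/r\le k^2\le f^2+Nf/r.
\end{equation}
\end{lem}
\begin{proof}
Put $\xi=rf$. Differentiating \eqref{ric} we get $r^2f''/f=(N-1)(1-z)-2\xi z$, and hence
\[
rz'=(N-1+z)(1-z)-2\xi z,\qquad r\xi'=\xi(1+z).
\]
Near the origin $z=1-2\xi/(N+2)+O(\xi^2)$, so both bounds hold strictly there. At a point where $z$ equals $z_M=M/(M+2\xi)$, we have
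\[
r(z-z_M)'=(1-z)(N-1-M+2z+z^2).
\]
This is positive for $M=N-1$ and negative for $M=N+3$, so the bounds persist. The lower bound is equivalent to $f''\le0$.
\end{proof}

For $k>b$ and $a>0$, let $F_a$ solve \eqref{ric} with $F_a(a)=-b$. As long as $F_a\le0$ we have $F_a'\ge k^2-b^2$. So $F_a$ vanishes at a point $a_*$ with
\begin{equation}\label{astar}
a<a_*\le a+b/(k^2-b^2).
\end{equation}
After $a_*$, the function $F_a'$ stays positive, because $F_a''=(N-1)F_a/r^2>0$ at a zero of $F_a'$. Since $F_a<f$, the solution is defined and strictly increasing on $[a,\infty[$. The difference $g=f-F_a$ satisfies
\begin{equation}\label{gform}
g(r)=g(s)\Big(\frac sr\Big)^{N-1}\exp\Big(-\int_s^r(f+F_a)\Big).
\end{equation}
For $a=0$ we put $F_0=f$ and $a_*=0$.

Green's formula, applied to $\exp\int F_a$ and to the first eigenfunction of the shell (the ball if $a=0$), shows that
\begin{equation}\label{sign}
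\lambda_1(\beta,B_R\setminus\overline{B_a})+k^2\quad\text{has the sign of}\quad F_a(R)-b.
\end{equation}
Define $\phi_a=1$ for $r\le a_*$ and $\phi_a=\exp\int_{a_*}^rF_a$ for $r\ge a_*$. An integration by parts gives, for $R\ge a_*$,
\begin{equation}\label{radial}
F_a(R)\phi_a(R)^2P(B_R)-\int_{B_R}\cE(\phi_a)=k^2\omega(R^N-a_*^N).
\end{equation}

\begin{lem}\label{cross}
Let $N\ge9$ and $0<a\le1/3$. The function $b\mapsto\lambda_1(-b,A_a)-\lambda_1(-b,B_1)$ has positive derivative at each of its zeros in $]0,\infty[$.
\end{lem}
\begin{proof}
Let $-k^2$ be the common eigenvalue and $R=(1+a^N)^{1/N}$, so that $f(1)=F_a(R)=b$. Let $u$ be the eigenfunction of $A_a$, and put $p_i=a^{N-1}u(a)^2$, $p_o=R^{N-1}u(R)^2$. The derivative of $r^N(k^2u^2-u'^2)-(N-2)r^{N-1}uu'$ is $2k^2r^{N-1}u^2$. Hence
\[
2k^2\frac{\int_{A_a}u^2}{\int_{\de A_a}u^2}=(k^2-b^2)\frac{Rp_o-ap_i}{p_o+p_i}-(N-2)b .
\]
For the ball, the fraction on the right is replaced by $1$. So we must prove that $(1+a)p_i<(R-1)p_o$.

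Put $I=\int_a^Rg$. By \eqref{gform}, $p_i/p_o=e^Ig(R)/g(a)$. The concavity of $f$ gives $g(R)\le bz(1)(R-1)$ and $g(a)\ge b(1+a)$. It is therefore enough to show that $e^{-I}>z(1)$.

Let $U$ and $K$ be the regular and the decaying positive radial solutions, normalized by $U(a)=K(a)=u(a)$, and put $\gamma=-K'(a)/K(a)$. The function $v=r^{(N-1)/2}K$ decays and satisfies $v''\ge k^2v$. So $-v'\ge kv$, which yields
\[
\gamma\ge k+\frac{N-1}{2a}\ge b+N+3.
\]
We have $u=\alpha U+(1-\alpha)K$, with $\alpha=(\gamma-b)/(\gamma+f(a))<1$. By Lemma \ref{lemf},
\[
e^{-I}=\frac{u(R)}{U(R)}>\alpha\ge\frac{\gamma-b}{\gamma+b}\ge\frac{N+3}{N+3+2b}\ge z(1).\qedhere
\]
\end{proof}

\section{Comparison results}
The first two propositions hold for every $N\ge2$. They involve the equation
\begin{equation}\label{char}
\varrho'(t)=-\frac{\varrho(t)}{B(t,\varrho(t))},\qquad B(t,L)=(k^2-t^2)L+(N-1)t .
\end{equation}
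By \eqref{ric}, the inverse function of $-F_a$ solves \eqref{char} on $[0,b]$, with $\varrho(0)=a_*$ and $\varrho(b)=a$.

\begin{prop}\label{cones}
Let $0<T<k$, and let $w\ge0$ be continuous on $\R^N$, with $|\{w>0\}|=\omega R^N$ and $0<R<\infty$. Suppose that $\Delta\psi+|\nabla\psi|^2\le k^2$ at every point where a $C^2$ function $\psi$ touches $w$ from below with $|\nabla\psi|\le T$. Then
\[
\big|\{z:\ \min_x\,(w(x)+T|x-z|)<w(z)\}\big|\le\omega\varrho(T)^N,
\]
where $\varrho$ solves \eqref{char} with $\varrho(0)=R$.
\end{prop}
\begin{proof}
For $0<t\le T$ put
\[
U(z,t)=\min_x\,(w(x)+t|x-z|),
\]
and let $\ell(z,t)$ be the least distance from $z$ to a minimizer. The function $U$ is concave in $t$, and $\ell$ is its right derivative, hence nonincreasing in $t$. On the open set $\{\ell>0\}=\{U<w\}$, the function $U$ is locally semiconcave in $(z,t)$. By Alexandrov's theorem it has a second order expansion at almost every point of this set.

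Let $m(t,L)=|\{z:\ell(z,t)>L\}|$. We have to estimate $m(T,0)$. Since $\ell(z,t)\le\dist(z,\{w=0\})$, the Brunn--Minkowski inequality gives
\begin{equation}\label{init}
m(t,L)\le\omega(R-L)_+^N.
\end{equation}

\emph{Step 1: the speed of $\ell$.} Take a point $(z,t)$ with $\ell>0$ where the expansion exists. Let $x=z-\ell v$ be the minimizer, so that $|v|=1$, $\nabla_zU=tv$ and $U_t=\ell$. Since $U(\cdot,t)$ is affine on $[x,z]$, we have $D_z^2U\,v\cdot v=0$. Define $\kappa$ by $\Delta_zU=(N-1)t\kappa$.

For $y\perp v$, $s\in\R$ and parameters $\alpha,\gamma\in\R$, put
\[
\psi(x+y+sv)=U(z+\gamma y,t+\alpha s)-(t+\alpha s)\,|(\ell-s)v+(\gamma-1)y|.
\]
This function touches $w$ from below at $x$, with gradient $tv$. Applying the hypothesis to its Taylor polynomial, lowered by an arbitrarily small quadratic term, we obtain
\[
(N-1)t\Big(\gamma^2\kappa-\frac{(\gamma-1)^2}\ell\Big)+\alpha^2U_{tt}+2\alpha\le k^2-t^2 .
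\]
Optimizing in $\alpha$ and $\gamma$, we find $\ell\kappa<1$, $U_{tt}<0$ and
\[
\frac{(N-1)t\kappa}{1-\ell\kappa}+\frac1{|U_{tt}|}\le k^2-t^2 .
\]
With $B=B(t,\ell)$ and $\mu=(k^2-t^2)/B$, this says that $\kappa<\mu$ and
\[
|U_{tt}|\ge\frac{1-\ell\kappa}{B(\mu-\kappa)}=\frac\ell B+\frac{(N-1)t}{B^2(\mu-\kappa)} .
\]
The substitution $y=(1+s\kappa)/(1+\mu s)$ shows that
\[
\int_0^\infty(1+s\kappa)_+^{N-1}(1+\mu s)^{-N-1}ds=\frac{1-(\kappa/\mu)_+^N}{N(\mu-\kappa)} .
\]
Define $j(t,L)=N(N-1)t/B(t,L)^2$ and $p(t,L,s)=(1+\mu(t,L)s)^{-N-1}$. We have obtained
\begin{equation}\label{speed}
|U_{tt}|\ge\frac{1-\ell\kappa}{B(\mu-\kappa)}\ge\frac\ell B+j(t,\ell)\int_0^\infty(1+s\kappa)_+^{N-1}p(t,\ell,s)\,ds,
\end{equation}
and the second inequality is an equality when $\kappa\le0$.

\emph{Step 2: a Jacobian estimate.} For almost every $t$, every $s>0$ and every Borel function $g\ge0$, we claim that
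\begin{equation}\label{hk}
\int_{\{\ell>s\}}g(\ell-s)\,dz\le\int_{\{\ell>0\}}g(\ell)(1+s\kappa)_+^{N-1}dz .
\end{equation}
Fix $\delta>0$. Given $z$ with $\ell(z)\ge s+\delta$ and a nearest minimizer $x=z-\ell v$, put $z'=z-sv$. By the triangle inequality, $x$ is a minimizer for $z'$, and $\ell(z')=\ell(z)-s$. Moreover
\[
U(z,t)-t|y-z|\le U(y,t)\le w(x)+t|y-x|\qquad\text{for all }y,
\]
with equalities at $y=z'$. So $U(\cdot,t)$ is touched from both sides at $z'$ by paraboloids whose openings depend only on $t,s,\delta$. It follows that $v=\nabla_zU/t$ is Lipschitz on the set of these points $z'$.

The map $z'\mapsto z'+sv(z')$ sends this set onto $\{\ell\ge s+\delta\}$. Its differential $I+sD^2_zU/t$ is nonnegative, by the lower bound above. Its Jacobian is therefore at most $(1+s\kappa)_+^{N-1}$, by the arithmetic-geometric mean inequality on $v^\perp$. The area formula gives \eqref{hk} as $\delta\to0$.

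Combining \eqref{speed} and \eqref{hk}, we obtain
\begin{equation}\label{rate}
\begin{split}
\int_{\{\ell>0\}}g(\ell)\Big(|U_{tt}|-\frac\ell B\Big)dz
&\ge\int_0^\infty g(L)j(t,L)\int_{\{\ell>L\}}p(t,L,\ell-L)\,dz\,dL\\
&=\int_0^\infty g\,j\,(m-\overline m)\,dL .
\end{split}
\end{equation}
Here $\overline m(t,L)$ is the mean of $m(t,L+s)$ with respect to the probability measure $-\de_sp(t,L,s)\,ds$ on $]0,\infty[$.

\emph{Step 3: comparison.} Fix $t_0\in\,]0,T[$. For $t\in[t_0,T]$ and $L>0$, let $\sigma(t,L)$ be the value at time $T$ of the solution of \eqref{char} through $(t,L)$. Then $\sigma_L>0$ and $\sigma_t=\sigma_LL/B$.

Let $\Theta$ be a nondecreasing $C^1$ function vanishing near $0$. Since $\ell$ is nonincreasing in $t$, the derivative of $t\mapsto\Theta(\sigma(t,\ell(z,t)))$ has nonpositive singular part. Its absolutely continuous part is $-\Theta'(\sigma)\sigma_L(|U_{tt}|-\ell/B)$. Integrate in $z$ and use \eqref{rate}. Regarding $m$ as a function of $(t,\sigma)$, we get
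\begin{equation}\label{lin}
\de_tm\le j\,(\overline m-m),
\end{equation}
in the sense that this holds after integration against $\Theta'(\sigma)\,d\sigma$ and between any two times.

Let $\varrho$ now solve \eqref{char} with $\varrho(t_0)=R$. The function $m_0(t,L)=\omega(\varrho(t)-L)_+^N$ satisfies \eqref{lin} with equality. Indeed, let $L(t)<\varrho(t)$ be another solution of \eqref{char}, and take $\ell=L$, $\kappa=-1/(\varrho-L)$ in \eqref{speed}. The middle term is then $-\varrho'$, so
\[
-(\varrho-L)'=j\int_0^\infty\Big(1-\frac s{\varrho-L}\Big)_+^{N-1}p\,ds .
\]
Multiplying by $N\omega(\varrho-L)^{N-1}$ and integrating by parts in $s$ gives the assertion.

Put $M(t)=\sup_{L>0}(m-m_0)_+$, which equals the essential supremum because $m$ is right continuous in $L$. We have $M(t_0)=0$ by \eqref{init}, and $j\le J:=2/t_0$. Hence $\de_t\big(e^{Jt}(m-m_0)\big)\le Je^{Jt}M(t)$, and so
\[
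e^{Jt}M(t)\le J\int_{t_0}^te^{Js}M(s)\,ds .
\]
By Gronwall's lemma $M\equiv0$. We conclude by letting $L\to0$ and then $t_0\to0$.
\end{proof}

\begin{prop}[Cavity inequality]\label{cavity}
Let $0<b<k$, and let $D$ be a bounded open set of finite perimeter with $|D|=\omega a^N>0$. Then
\[
\sup_\varphi\Big\{b\int_{\de^*D}\varphi^2-\int_{\R^N\setminus D}\cE(\varphi)\Big\}\ge k^2\omega(a_*^N-a^N),
\]
where the supremum is taken over Lipschitz functions $\varphi\ge1$.
\end{prop}
\begin{proof}
Put $G=\R^N\setminus D$. We may assume $Q_G\ge0$ on Lipschitz functions with compact support. Otherwise the supremum is infinite, as is seen by taking $\varphi=1+s|\zeta|$ with $Q_G(\zeta)<0$ and $s\to\infty$. Fix $\delta>0$ and $0<T<T'<b'<b$.

\emph{Step 1: an obstacle problem.} Here $\inf\chi>0$. By Lemma \ref{moll}(2), the functional
\[
Q^\eps(\zeta)+2\int(k^2\chi-b'\pi)\zeta
\]
has a minimizer among the nonnegative functions $\zeta\in H^1\cap L^1(\R^N)$. Put $u=1+\zeta$ and $K=\{u>1\}$. By the regularity theory for the obstacle problem \cite[Chapter IV]{KS}, $u\in W^{2,q}_{loc}$ for all $q<\infty$, $\mathcal Lu\ge0$, and
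\[
\dive(\chi\nabla\zeta)=(k^2\chi-b'\pi)\,u\,1_K .
\]
Testing with cut-off functions and using $\zeta\in L^1$, we get $k^2\int_K\chi u=b'\int_K\pi u$. In particular $|K|<\infty$. Testing also with $\zeta$ and adding, we get
\[
\int_K\chi(|\nabla u|^2+k^2u^2)=b'\int_K\pi u^2.
\]
Since $\int(1-\chi)=|D|$, it follows that
\[
b\int\pi u^2-\int\chi\,\cE(u)\ge k^2\int_K\chi\ge k^2(|K|-|D|).
\]
The function $\varphi=(u^2*\eta_\eps)^{1/2}\ge1$ is Lipschitz, and $|\nabla\varphi|^2\le|\nabla u|^2*\eta_\eps$ by the Cauchy--Schwarz inequality. So the supremum in the statement is at least $k^2(|K|-|D|)$.

\emph{Step 2: the size of $K$.} Put $w=\log u$ and $D_\delta=\{\dist(\cdot,G)>\delta\}$. We claim that, for small $\eps$, every $z\in D_\delta$ satisfies $\min_x(w(x)+T|x-z|)<w(z)$.

If not, $w(x)\ge w(z)-T|x-z|$ for all $x$. Let $s=(T'-T)\delta/(2T')$. The function $w(x)+T'(s^2+|x-z|^2)^{1/2}$ attains its minimum at a point $x'$ with $(T'-T)|x'-z|\le T's$. Thus $\dist(x',G)\ge\delta/2$. At $x'$, \eqref{touch} gives
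\[
(b'-T')\pi/\chi\le k^2+NT'/s,
\]
which contradicts Lemma \ref{moll}(1) for small $\eps$.

By \eqref{touch}, Proposition \ref{cones} applies to $w$. It gives $|D_\delta|\le\omega\varrho(T)^N$, where $\omega\varrho(0)^N=|K|$. Now let $\delta\to0$ and $T\to b$. The solutions of \eqref{char} are ordered and depend continuously on their data, and the one with $\varrho(b)=a$ has $\varrho(0)=a_*$. Hence $\liminf|K|\ge\omega a_*^N$.
\end{proof}

In high dimension, a domain which does at least as well as the ball has an extremely small isoperimetric deficit.

\begin{prop}\label{apriori}
Let $N$ be large and $0<b\le\sqrt N$. If $|\Omega|=\omega$ and $\lambda_1(\beta,\Omega)\ge\lambda_1(\beta,B_1)$, then
\[
P(\Omega)\le\big(1+N^{-\sqrt N/9}\big)N\omega .
\]
\end{prop}
\begin{proof}
Let $k^2=-\lambda_1(\beta,B_1)$, so that $f(1)=b$ and $Q_\Omega\ge0$. Put $s=1-\log N/(8\sqrt N)$.

\emph{Step 1: a pointwise inequality.} With $z$ as in Lemma \ref{lemf}, let $y$ solve on $[s,1]$
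\begin{equation}\label{yeq}
y'=\frac yr\Big(1+(N-1)\frac{1-z}z\Big)+f^2\,\frac{1-z}z,\qquad y(1)=\frac b2 .
\end{equation}
By that lemma, $0\le(1-z)/z\le2rb/(N-1)$. So, as long as $y\ge0$, we have $0\le y'\le(1/r+2b)y+2b^3/(N-1)$. Integrating backwards,
\[
\frac{y(r)}r\ge\frac b2e^{-2b(1-r)}-\frac{b^2}{(N-1)s}>0,
\]
because $e^{2b(1-s)}\le N^{1/4}$. Thus $y$ is positive and increasing.

Define $\hat y(f(r))=y(r)$, and extend $\hat y$ to an increasing $C^1$ function on $[0,b]$ which is linear near $0$. Put $Y(\xi)=\hat y(|\xi|)\xi/|\xi|$. Then $DY\ge0$ and $|Y|\le b/2$.

Let $t=|\xi|=f(r)$ with $s<r<1$. We claim that every symmetric matrix $A\ge0$ with $\tr A\le k^2-t^2$ satisfies
\begin{equation}\label{calib}
\tr(DY(\xi)A)+t^2\ge\gamma(t)\det A,\qquad\gamma(t)=\frac{y'+(N-1)y/r+f^2}{f'\,(f/r)^{N-1}} .
\end{equation}
Let $\alpha_1=A\xi\cdot\xi/t^2$ and $(N-1)\alpha_2=\tr A-\alpha_1$. Then $\det A\le\alpha_1\alpha_2^{N-1}$. The function
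\[
\frac{\hat y'\alpha_1+(N-1)\hat y\,\alpha_2/t+t^2}{\alpha_1\alpha_2^{N-1}}
\]
is convex and nonincreasing in $(\alpha_1,\alpha_2)$. Equation \eqref{yeq} says exactly that its gradient at $(f',f/r)$ is parallel to $(1,N-1)$. By \eqref{ric}, this point therefore minimizes the function on $\{\alpha_1+(N-1)\alpha_2\le k^2-t^2\}$. This proves \eqref{calib}.

\emph{Step 2: a supersolution.} Take $G=\Omega$ in Lemma \ref{moll}, and fix $f(s)<T<T'<b'<b$. By the Lax--Milgram theorem, $\mathcal Lu=k^2\chi$ has a smooth solution in the space $H^1(\chi\,dx)$. Since $\mathcal L(u-1)=b'\pi\ge0$, testing with $(u-1)_-$ gives $u\ge1$. Put $w=\log u$. Integrating \eqref{logeq} against squares of cut-off functions, we find
\begin{equation}\label{divw}
k^2\omega\ge b'P(\Omega)+\int\chi|\nabla w|^2 .
\end{equation}

Choose $M$ such that $(b'-T')\pi/\chi>k^2+NT'$ outside $B_M$. For any $x_0$, the function
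\[
\psi(x)=T'\big(|x_0|-M-(1+|x-x_0|^2)^{1/2}\big)
\]
lies below $w$. Indeed, a negative minimum of $w-\psi$ would be attained outside $B_M$, contradicting \eqref{touch}. Therefore $w(x_0)\ge T'(|x_0|-M-1)$, and every $\xi\in B_T$ is the slope of an affine function supporting $w$.

\emph{Step 3: conclusion.} Let $\mathcal C$ be the set of contact points with slopes in $B_T$. On $\mathcal C$ we have $D^2w\ge0$. By \eqref{touch}, also $\Delta w\le k^2-|\nabla w|^2$ and $(b'-T)\pi/\chi\le k^2$ there. By Lemma \ref{moll}(1), $\mathcal C$ lies in a neighbourhood of $\overline\Omega$ which shrinks as $\eps\to0$. Hence $\int_{\mathcal C}(1-\chi)\to0$.

Let $\tilde w$ be the supremum of these affine functions. It is convex, and its first and second derivatives agree with those of $w$ a.e.\ on $\mathcal C$. Its mollifications $\tilde w_i$ satisfy $\dive Y(\nabla\tilde w_i)\ge0$ and $\int\chi\dive Y(\nabla\tilde w_i)\le\frac b2P(\Omega)$. By Fatou's lemma,
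\[
\frac b2P(\Omega)\ge\int_{\mathcal C}\chi\tr(DY(\nabla w)D^2w).
\]
Insert this in \eqref{divw}, and use \eqref{calib} and the area formula for $\nabla w$ on $\mathcal C$. The integrands are bounded on $\mathcal C$, so we may let $\eps\to0$ and then $T\to b$. We get
\[
k^2\omega\ge\frac b2P(\Omega)+\int_{f(s)<|\xi|<b}\gamma\,d\xi=\frac b2P(\Omega)+\int_{B_1\setminus B_s}\big(\dive(y\theta)+f^2\big)dx .
\]
On the other hand, $k^2\omega=bN\omega+\int_{B_1}f^2$ by \eqref{ric}. Subtracting,
\[
P(\Omega)-N\omega\le N\omega\,s^{N-1}(1+2b/N),
\]
and the result follows.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $k^2=-\lambda_1(\beta,\Omega)$, so that $k>b$ by \eqref{easy}. Let $\psi_i$ be a maximizing sequence in Proposition \ref{cavity}, and put $\varphi_i=\max\{\phi_a,\psi_i\}$. By \eqref{basic},
\[
k^2|\Omega|\ge Q_\Omega(\varphi_i)+b\int_{\de B_R}\varphi_i^2-\int_{B_R}\cE(\phi_a)+k^2\omega(a_*^N-a^N)-\eps_i,
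\]
with $\eps_i\to0$. This is impossible if $a_*\ge R$, since then $\cE(\phi_a)=0$ in $B_R$. So $a_*<R$, and \eqref{radial} gives
\[
Q_\Omega(\varphi_i)+b\int_{\de B_R}(\varphi_i^2-\phi_a^2)+(b-F_a(R))\phi_a(R)^2P(B_R)\le\eps_i .
\]
Hence $F_a(R)\ge b$, which by \eqref{sign} is the desired inequality.

If equality holds, then $F_a(R)=b$. So $Q_\Omega(\varphi_i)\to0$ and $\varphi_i\to\phi_a(R)$ in $L^2(\de B_R)$. Because $\lambda_1$ is simple and isolated, the $H^1$ distance from $\varphi_i$ to the first eigenspace tends to zero. Thus the eigenfunction $u$ is constant on $\de B_R$.

Then $u$ has the Cauchy data of a radial solution on $\de B_R$, and by unique continuation it coincides with that solution in $\Omega\setminus\{0\}$. The boundary condition now reads $F_a(r)\nu_r=b$ a.e.\ on $\de D\cap\{r>a\}$. Since $|F_a|<b$ on $]a,R[$, we get $\de D\subset\overline{B_a}$. Hence $D\subset B_a$, and $|D|=|B_a|$ forces $D=B_a$.
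\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We first check that the maximum over $a$ is attained. Shells with $a\ge1$ do worse than the ball, by Proposition \ref{apriori}. So do shells with $a>0$ small. Indeed, let $k^2=-\lambda_1(\beta,B_1)$ and $R=(1+a^N)^{1/N}$. As $a\to0$, the quantity $f(R)-b$ is of order $a^N$, while $g(R)$ is of order $a^{N-1}$ by \eqref{gform}. So $F_a(R)<b$. The claim follows by continuity in $a>0$.

It is now enough to consider a domain with $\lambda_1(\beta,\Omega)\ge\lambda_1(\beta,A_a)$ for all $a\ge0$, and to prove that it is a translate of some $A_a$. Put $k^2=-\lambda_1(\beta,\Omega)$. By \eqref{easy}, the isoperimetric inequality and \eqref{fbounds},
\begin{equation}\label{kbounds}
bN\le k^2\le b(N+b).
\end{equation}
We use the parameters
\[
d=N^{-1/2},\qquad l=N^{-2},\qquad\eta=N^{-\sqrt N/20},\qquad\Gamma=\tfrac1{25}\sqrt N\log N,
\]
and the thin layer $\Lambda=\{|r-1|<l\}$. Note that $\Gamma/\sqrt N\to\infty$.

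\emph{Step 1: choice of the origin.} Choose the origin so as to minimize
\[
\int_{\Omega\triangle B_1}\min\{|r-1|,l\}\,dx .
\]
By Proposition \ref{apriori} and \eqref{fmp}, the minimum is at most $l\eta\omega$. Up to a constant, this integral equals $\int_\Omega\max\{-l,\min\{r-1,l\}\}\,dx$. So its minimality gives
\begin{equation}\label{centre}
\int_{\Omega\cap\Lambda}\theta\,dx=0,\qquad\big|(\Omega\triangle B_1)\cap\{|r-1|\ge l/4\}\big|\le4\eta\omega .
\end{equation}
Moreover, by the divergence theorem,
\[
\int_{\de\Omega}(1-\nu_r)=P(\Omega)-N\omega+(N-1)\int(1_{B_1}-1_\Omega)\Big(\frac1r-1\Big)\le4\eta N\omega .
\]
Here we used $|1/r-1|\le2\min\{|r-1|,l\}/l$ for $r\ge1/2$, and $(N-1)\int_{B_{1/2}}1/r=2^{1-N}N\omega$.

It follows that the directions $\theta$ whose ray enters $\Omega$ at some point of $\{|r-1|<2d\}$ have relative measure at most $4e^{3\sqrt N}\eta$. By \eqref{centre}, there are radii $s_\pm$ with $l/4<\pm(s_\pm-1)<l/2$ such that $\Omega\triangle B_1$ has relative measure at most $CN\eta$ in $\de B_{s_\pm}$. If $r>s_+$ and $r\theta\in\Omega$, then either $s_+\theta\in\Omega$ or the ray enters $\Omega$ between $s_+$ and $r$. The same argument applies to $r<s_-$ and $r\theta\notin\Omega$.

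Therefore, for a.e.\ $r$ with $l/2\le|r-1|\le2d$, the set $\Omega\triangle B_1$ has relative measure at most $e^{-\Gamma}$ in $\de B_r$. By \eqref{levy}, for these radii,
\begin{equation}\label{slice}
\cH^{N-2}(\de\Omega\cap\de B_r)\ge h\,\cH^{N-1}\big((\Omega\triangle B_1)\cap\de B_r\big),\qquad h=c_0\sqrt{N\Gamma},
\end{equation}
with $c_0$ an absolute constant.

\emph{Step 2: the comparison shell.} Choose $r_1\in\,]1-d,1-d+1/N[$ with $\cH^{N-1}(\de\Omega\cap\de B_{r_1})=0$. Put
\[
D=B_{r_1}\setminus\overline\Omega,\qquad O=\Omega\cup B_{r_1},\qquad|D|=\omega a^N,\qquad\rho=(1+a^N)^{1/N},
\]
so that $|O|=|B_\rho|$. Write $F=F_a$. By our assumption and \eqref{sign},
\[
b_1:=F(\rho)\le b.
\]

By \eqref{centre}, $a^N\le4\eta$. By \eqref{astar} and \eqref{kbounds}, $a_*\le a+2/N$, and so $a_*^N\le C\eta$. Hence \eqref{gform} with $s=a_*$ gives $0\le f-F\le Cbe^{-\Gamma}$ on $[1-d,1+d]$. Together with \eqref{ric}, \eqref{kbounds} and Lemma \ref{lemf}, this yields
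\begin{equation}\label{Fest}
F=b(1+o(1)),\qquad|F'|\le2b\qquad\text{on }[1-d,1+d].
\end{equation}
In particular, by \eqref{ric} at $r=\rho$,
\begin{equation}\label{krho}
k^2=b_1^2+(N-1)b_1/\rho+F'(\rho)\le b_1(N+C\sqrt N).
\end{equation}
Define
\[
\phi(r)=\phi_a(\min\{r,1+d\}),\qquad W=b_1\phi^2,\qquad W_0=W(\rho).
\]
Since $bd\le1$, we have $e^{-3}W_0\le W\le e^3W_0$ for $r\ge1-d$.

\emph{Step 3: separating the cavities from the outer boundary.} Let $r_2=r_1+2/N$ and $\Sigma=\{r_1<r<r_2\}$. Let $\zeta(r)$ be $0$ for $r\le r_1$, $1$ for $r\ge r_2$, and affine in between. In $\Sigma$, the field $X=-b(1-\zeta)\theta$ satisfies
\[
\dive X+|X|^2\le bN/2+b^2\le k^2 .
\]
For a Lipschitz function $\psi\ge1$, the divergence theorem for $\psi^2X$ in $\Sigma\setminus\overline\Omega$ gives
\[
b\int_{\de B_{r_1}\setminus\overline\Omega}\psi^2\le\int_{\de\Omega\cap\Sigma}b(1-\zeta)\psi^2+\int_{\Sigma\setminus\Omega}(\cE(\psi)+k^2).
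\]
So Proposition \ref{cavity} implies
\[
\sup_\psi\Big\{\int_{\de\Omega}b(1-\zeta)\psi^2-\int_\Omega\cE(\psi)\Big\}\ge k^2\omega(a_*^N-a^N)-k^2|\Sigma\setminus\Omega| .
\]
If $a=0$, this holds with $\psi=1$.

Now use \eqref{basic} with $\varphi=\max\{\phi,\psi\}$, noting that $b\varphi^2\ge\zeta W+b(1-\zeta)\psi^2$. Since $|\Omega|=\omega(\rho^N-a^N)$, we obtain
\begin{equation}\label{deficit}
\mathcal D:=\int_{\de\Omega}\zeta W-\int_O\cE(\phi)-k^2\omega(\rho^N-a_*^N)-k^2|\Sigma\setminus\Omega|\le0 .
\end{equation}
We shall deduce from \eqref{deficit} that $S=O\triangle B_\rho$ is a null set.

\emph{Step 4: a radial vector field.} Define a Lipschitz function $\kappa(r)$, with $0\le\kappa\le\zeta$, by
\[
\kappa=\begin{cases}
0,&r\le r_2,\\
\min\{1,(1+d)(1-e^{-N(r-r_2)})\},&r_2\le r\le1+d,\\
(1+2d-r)_+/d,&r\ge1+d.
\end{cases}
\]
It first reaches the value $1$ at a radius $r_3<1-d/2$. Put
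\[
q=\dive(\kappa W\theta)-|\nabla\phi|^2-k^2\phi^2 .
\]
By the divergence theorem, \eqref{radial} and $|O|=|B_\rho|$,
\begin{equation}\label{D2}
\mathcal D=\int_{\de\Omega}(\zeta-\kappa\nu_r)W+\int(1_O-1_{B_\rho})(q-q(\rho))-k^2|\Sigma\setminus\Omega| .
\end{equation}
Here $q(\rho)=-F'(\rho)\phi(\rho)^2$, so $|q(\rho)|\le CW_0$. The set $S$ is contained in $\{r\ge r_1\}$, and we estimate the volume terms region by region.

\begin{itemize}
\item In $\Sigma$ we have $q\le-k^2$. So the last two terms of \eqref{D2} together contribute at least $-CW_0|S\cap\Sigma|$.

\item For $r_2<r<r_3$ we have $\kappa'+N\kappa=N+\sqrt N$, $(N-1)/r+2F\le N+C\sqrt N$ and $k^2\ge b_1N$. Hence $q-q(\rho)\le C\sqrt NW_0$.

\item For $r_3<r<1+d$, by \eqref{krho},
\[
q-q(\rho)=\phi^2\Big[b_1(N-1)\Big(\frac1r-\frac1\rho\Big)-(F-b_1)^2\Big]-F'(\rho)\big(\phi^2-\phi(\rho)^2\big).
\]
By \eqref{Fest}, $|q-q(\rho)|\le(1+o(1))NW|r-\rho|$.

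\item For $r>1+d$, the function $W\ge W_0$ is constant, and $q-q(\rho)\ge-W(N(1-\kappa)+C\sqrt N)$ by \eqref{krho}.
\end{itemize}

In the last region we also use part of the boundary term. For $s>1+d$ we have $|\Omega\setminus B_s|\le e^{-\Gamma}\omega$. So the isoperimetric inequality gives, for a.e.\ such $s$,
\[
\cH^{N-1}(\de\Omega\setminus B_s)+\cH^{N-1}(\Omega\cap\de B_s)\ge(N+\Gamma)|\Omega\setminus B_s| .
\]
Averaging over $1+d<s<1+2d$, we get
\[
\int_{\de\Omega\setminus B_{1+d}}(1-\kappa)\ge\int_{\Omega\setminus B_{1+d}}\big((N+\Gamma)(1-\kappa)-\sqrt N\big).
\]

Let $\hat\kappa=1$ for $r\le1+d$ and $\hat\kappa=\kappa$ for $r\ge1+d$, and put
\[
V=\tfrac12e^{-3}W_0\,\zeta\hat\kappa,\qquad I=\int_{\de\Omega\cap\Lambda}(1-\nu_r).
\]
For $r\le1+d$ we have $\zeta-\kappa\nu_r\ge\zeta(1-\nu_r)/2$. For $r>r_3$ we have $\zeta-\kappa\nu_r=\kappa(1-\nu_r)+(1-\kappa)$. Moreover $W=(1+o(1))W_0$ on $\Lambda$. Collecting all these estimates,
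\begin{equation}\label{D3}
\begin{split}
\mathcal D\ge{}&\int_{\de\Omega}V(1-\nu_r)+\frac9{10}W_0I-(1+o(1))NW_0\int_{S\cap\Lambda}|r-\rho|\\
&+W_0\int_{S\setminus\Lambda}\Big(\Gamma(1-\hat\kappa)-C\min\{N|r-1|,\sqrt N\}\Big).
\end{split}
\end{equation}

\emph{Step 5: outside the thin layer.} Put
\[
\sigma(r)=\min\Big\{\frac h8\Big(|r-1|-\frac l2\Big)_+,\frac h{4N}\Big\},\qquad\tau=1-\sqrt{1-\sigma^2}.
\]
Since $\sigma\le1/2$, we have $\sigma^2/2\le\tau\le\sigma^2$ and $|\tau'|\le\sigma h/4$. The Cauchy--Schwarz inequality gives $1-\nu_r\ge\sigma|\nu_\tau|-\tau\nu_r$. By the coarea formula, \eqref{slice} and the divergence theorem, recalling that $\tau(\rho)=0$,
\[
\int_{\de\Omega}V(1-\nu_r)\ge\int_SV\sigma h-\int(1_O-1_{B_\rho})\dive(V\tau\theta).
\]
For $r>\rho$ we have $V'\le0$, and so $\dive(V\tau\theta)\le V(\sigma h/4+N\sigma^2)\le V\sigma h/2$. For $r<\rho$ we have $V'\ge0$ and $\dive(V\tau\theta)\ge V'\tau-V\sigma h/4$.

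Outside $\Lambda$ we have $\sigma h\ge c\Gamma\min\{N|r-1|,1\}$. In $\Sigma$, where $V$ may be small, we have instead $V'\tau\ge c\Gamma W_0$. Thus
\[
\int_{\de\Omega}V(1-\nu_r)\ge c\Gamma W_0\int_{S\setminus\Lambda}\hat\kappa\min\{N|r-1|,1\} .
\]
Since $\Gamma/\sqrt N\to\infty$, \eqref{D3} gives, for large $N$,
\begin{equation}\label{D4}
\frac{\mathcal D}{W_0}\ge\frac9{10}I-(1+o(1))N\int_{S\cap\Lambda}|r-\rho|+c\Gamma Nl\,|S\setminus\Lambda| .
\end{equation}

\emph{Step 6: inside the thin layer.} Here $r^N=1+o(1)$. Define on $\Sp$
\[
\delta(\theta)=\int_{1-l}^{1+l}(1_\Omega-1_{B_\rho})(r\theta)\,r^{N-1}dr,
\]
and let $\bar\delta$ be its mean value. Then $|\delta|\le2l$. Since $|O|=|B_\rho|$, we have $|\int\delta|\le|S\setminus\Lambda|$, and so $\int\bar\delta^2\le2l|S\setminus\Lambda|$.

If a ray does not enter $\Omega$ within $\Lambda$, it meets $S\cap\Lambda$ in an interval with an endpoint at $r=\rho$. The remaining directions have measure at most $2I$. Therefore
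\begin{equation}\label{loss}
\int_{S\cap\Lambda}|r-\rho|\le\Big(\frac12+o(1)\Big)\int_{\Sp}(\delta-\bar\delta)^2+2l\,|S\setminus\Lambda|+Cl^2I .
\end{equation}

Let $v=10N(10N-\Delta_{\Sp})^{-1}\delta$. It belongs to $W^{2,q}(\Sp)$ for all finite $q$, and $\|\nabla v\|_\infty\le C\sqrt Nl$ by \eqref{heat}. In $\Lambda$ put
\[
Z=-r\nabla v(\theta),\qquad\gamma=0.505\,|\nabla v(\theta)|^2r^{1-N}.
\]
For large $N$ we have $|Z|^2+(1-\gamma)^2\le1$, and hence $1-\nu_r\ge Z\cdot\nu-\gamma\nu_r$.

The field $Z$ is tangent to the spheres centred at the origin, and $\dive Z=-\Delta_{\Sp}v$. Along each ray, the number of exits from $\Omega$ within $\Lambda$ exceeds the number of entries by at most one. Consequently
\[
I\ge-\int_{\Sp}\delta\,\Delta_{\Sp}v-0.505\int_{\Sp}|\nabla v|^2=\sum_i\mu_im_i(1-0.505\,m_i)\,\delta_i^2 .
\]
Here $\delta_i$ are the coefficients of $\delta$ in an orthonormal basis of spherical harmonics with eigenvalues $\mu_i$, and $m_i=10N/(10N+\mu_i)$.

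By \eqref{centre}, the coefficients of degree one vanish. For the higher degrees $\mu_i\ge2N$. The factor $\mu_im_i(1-0.505\,m_i)$ is increasing in $\mu_i$, and it exceeds $9N/10$ at $\mu_i=2N$. So
\begin{equation}\label{poinc}
I\ge\frac9{10}N\int_{\Sp}(\delta-\bar\delta)^2 .
\end{equation}

From \eqref{deficit}, \eqref{D4}, \eqref{loss} and \eqref{poinc} we conclude that, for large $N$,
\[
0\ge\frac{\mathcal D}{W_0}\ge\frac15I+c\Gamma Nl\,|S\setminus\Lambda| .
\]
Hence $I=0$ and $|S\setminus\Lambda|=0$. Then \eqref{loss} and \eqref{poinc} give $|S|=0$.

Since $\Omega$ is Lipschitz, this means that $\Omega=B_\rho\setminus\overline D$, with $\overline D\subset\overline{B_{r_1}}$. If $a=0$, then $\Omega=B_1$. If $a>0$, the assumption $\lambda_1(\beta,\Omega)\ge\lambda_1(\beta,A_a)$ and Theorem \ref{main3} give $\Omega=A_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $0<b\le2\log N$ and $k^2=-\lambda_1(\beta,B_1)$. For $a>0$ put $R=(1+a^N)^{1/N}$. By Proposition \ref{apriori}, the shell $A_a$ does worse than the ball unless $a^{N-1}\le N^{-\sqrt N/9}$, which we assume from now on. By \eqref{sign}, we have $\lambda_1(\beta,A_a)\ge\lambda_1(\beta,B_1)$ if and only if
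\[
J:=\frac{g(R)}{f(R)-b}\le1 .
\]

By Lemma \ref{lemf}, both $f/r$ and $f'$ are equal to $b(1+O(\log N/N))$ on $]0,R]$. Since $f+F_a\ge-b$, \eqref{gform} gives $g\le2b(a/r)^{(N-1)/2}$, and so $\int_a^Rg=o(1)$. Writing $f+F_a=2f-g$ in \eqref{gform}, we obtain
\[
g(R)=(1+o(1))\,b(1+a)a^{N-1}e^{-b(1-a^2)},\qquad f(R)-b=(1+o(1))\frac{ba^N}N .
\]
Therefore
\[
\log J=\log N-b+\log\Big(1+\frac1a\Big)+ba^2+o(1).
\]
This is positive if $b\le\log N$. For $\log N\le b\le2\log N$, the minimum of $\log(1+1/a)+ba^2$ is $\frac12\log(2eb)+o(1)$. It is attained, up to $o(1)$, only when $a=(1+o(1))(2b)^{-1/2}$.

Define
\[
b_N=\inf\{b>0:\ \lambda_1(-b,A_a)\ge\lambda_1(-b,B_1)\text{ for some }a>0\}.
\]
The formula for $\log J$ shows that $b_N-\frac12\log(2eb_N)=\log N+o(1)$, which is the stated expansion. It also shows that, along a minimizing sequence, the radii $a$ are equal to $(1+o(1))(2\log N)^{-1/2}$. By compactness and continuity there is $a_N$ of this form such that
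\[
\lambda_1(-b_N,A_{a_N})=\lambda_1(-b_N,B_1),
\]
and no shell does better at $b=b_N$.

For large $N$ we have $b_N<\sqrt N$ and $a_N\le1/3$. So assertions (1) and (2) follow from Theorem \ref{main1}, and assertion (3) follows from Lemma \ref{cross}.
\end{proof}

\end{document}
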